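\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\nab}{\nabla}
\newcommand{\hal}{\tfrac12}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diverge}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{remark}[lem]{Remark}

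\title{Vortex filament dynamics for the\\ Bogoliubov--de Gennes equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the time-dependent Bogoliubov--de Gennes equation of BCS theory, which describes a superfluid Fermi gas, at zero temperature in a three-dimensional periodic box of side $L$. The density and the pair interaction are kept fixed as $L\to\infty$, so that the order parameter obeys no closed equation. We prove that quantized vortex filaments of arbitrary smooth shape move by their binormal curvature on the time scale $L^2/\log L$, for as long as this flow remains smooth and embedded. The result holds for all initial states, pure or mixed, whose energy is minimal to leading order given their vorticity, and it covers both the BCS and the BEC side of the crossover. The proof is a Gronwall argument for the excess energy. It relies on a correction to the momentum which removes the shear stress of the Cooper pairs.
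\end{abstract}

\noindent{\bf keywords:} Bogoliubov--de Gennes equation, BCS theory, vortex filaments, binormal flow, superfluidity

\section{Introduction}

\subsection{The model}

This paper concerns the motion of vortex lines in a superfluid gas of fermions, governed by the Bogoliubov--de Gennes equation
\begin{equation}\label{bdg}
i\,\frac{\log L}{2L^2}\,\partial_t\Gamma=[H_\Gamma,\Gamma],\qquad
\Gamma=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix},\qquad
H_\Gamma=\begin{pmatrix}h&\Delta_\Gamma\\ \bar\Delta_\Gamma&-h\end{pmatrix}.
\end{equation}
The gas occupies the torus $\Lambda=\R^3/L\mathbb{Z}^3$. The unknowns are two operators on $L^2(\Lambda)$, the one-particle density matrix $\gamma$ and the Cooper pair wave function $\alpha$. A bar denotes complex conjugation of the integral kernel. We call $\Gamma$ a \emph{state} if it is self-adjoint, $0\le\Gamma\le1$, and $\gamma,\alpha$ have smooth kernels. (No bound on higher derivatives of these kernels will be used.) In particular $\alpha(x,y)=\alpha(y,x)$. The Hamiltonian is given by
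\[
h=p^2-\mu,\qquad p=-i\nab,\qquad \Delta_\Gamma(x,y)=2V_L(x-y)\,\alpha(x,y).
\]
Here $\mu\in\R$ is the chemical potential and $V_L$ is the periodization of the pair interaction $V$, a real radial Schwartz function on $\R^3$. Neither $\mu$ nor $V$ depends on $L$. The factor in front of $\partial_t$ only fixes the unit of time.

The flow conserves the BCS energy
\begin{equation}\label{F}
\cF(\Gamma)=\Tr h\gamma+\iint V_L(x-y)\,|\alpha(x,y)|^2\,dx\,dy .
\end{equation}
This is the standard model of \cite{leggett,hhss,hs_review}, in which direct and exchange terms are omitted.

We assume that the gas has a stable $s$-wave superfluid ground state, in the following sense.
\begin{itemize}
\item[(S)] There is a real radial Schwartz function $\Delta\not\equiv0$ of $p\in\R^3$ such that $E:=\sqrt{h^2+\Delta^2}$ does not vanish, the operator $K:=E(p)+V$ on $L^2(\R^3)$ is nonnegative, and its kernel is spanned by the function with Fourier transform $\alpha_0:=\Delta/(2E)$.
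\end{itemize}
The relation $K\alpha_0=0$ is the BCS gap equation. By Lemma \ref{lem_S} below, (S) holds whenever
\begin{equation}\label{examples}
\hat V\le0,\qquad \hat V(0)<0,\qquad \mu>\inf\operatorname{spec}(p^2+V).
\end{equation}
These conditions restrict neither the strength of the coupling nor the density. We set
\[
\gamma_0=\frac12\Big(1-\frac hE\Big),\qquad
\Gamma_0=\begin{pmatrix}\gamma_0&\alpha_0\\ \alpha_0&1-\gamma_0\end{pmatrix},\qquad
\rho=(2\pi)^{-3}\int_{\R^3}\gamma_0\,dp .
\]
The Fourier multiplier $\Gamma_0$ is the ground state, and $\rho$ is its density per spin component. Energies are measured by $\cE(\Gamma)=\cF(\Gamma)-\cF(\Gamma_0)$.

A vortex is a line around which the phase of $\alpha$ winds. Its core has width of order one, and we consider lines of length of order $L$. In contrast with a vortex in a Bose condensate, the core carries fermionic bound states \cite{cdm}, and a moving vortex can break Cooper pairs. The forces which these excitations exert on a vortex have long been discussed in the physics literature, see \cite{kopnin}. The question addressed here is whether \eqref{bdg} nevertheless moves the line like a vortex filament in an ideal fluid.

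\subsection{Previous work}

The translation invariant theory of \eqref{F} was developed by Hainzl--Hamza--Seiringer--Solovej \cite{hhss} and Hainzl--Seiringer \cite{hs_gap}. The Cauchy problem is treated by Benedikter--Sok--Solovej \cite{bss}, and Chenn--Sigal \cite{chenn_sigal} studied stationary vortex lattices in a magnetic field.

An effective theory for the order parameter is known in two limits. Close to the critical temperature, Frank--Hainzl--Seiringer--Solovej \cite{fhss} derived the static Ginzburg--Landau functional. The time-dependent Ginzburg--Landau equation, however, is incompatible with the Bogoliubov--de Gennes dynamics in that regime \cite{fhss2}. In the limit of vanishing density, Hainzl--Schlein \cite{hainzl_schlein} derived the time-dependent Gross--Pitaevskii equation. Neither limit applies at fixed density and zero temperature. There, superfluid hydrodynamics has been obtained formally \cite{aatz}, and vortex motion has been studied by simulating \eqref{bdg} and related models \cite{bulgac,barresi}. To our knowledge no vortex motion law has been proved for \eqref{bdg}.

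More is known for the Gross--Pitaevskii equation. The point vortex law in two dimensions is due to Colliander--Jerrard \cite{cj} and Lin--Xin \cite{lx}. In three dimensions, convergence to the binormal flow is called the vortex filament conjecture. Jerrard \cite{jerrard} proved it for circles. Del Pino--Juneman--Musso--Wei \cite{djmw} recently constructed, for each smooth embedded binormal flow, a particular family of solutions whose filaments follow it. Jerrard--Smets \cite{jsmets} proved weak-strong uniqueness for the binormal flow, and Jerrard--Seis \cite{jseis} used their estimate to obtain a conditional result for the Euler equations.

Our result is for the fermionic equation itself. It applies to filaments of any smooth shape, and to every initial state with the right vorticity and energy.

\subsection{Main result and interpretation}

Let $\T=\R^3/\mathbb{Z}^3$ be the macroscopic torus. We detect vortices in two ways. The first uses the particle current
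\[
\mathbf j_\Gamma(x)=L\,\re\,(p\gamma)(Lx,Lx),\qquad x\in\T .
\]
The second uses an order parameter. Fix a real radial $\chi\in C_c^\infty(\R^3)$ with integral one, and define on $\Lambda$
\begin{equation}\label{psi}
\psi_1(y)=n^{-1}\big(\alpha_0(p)\alpha\big)(y,y),\qquad \psi=\chi*\psi_1,\qquad j=\hal\im(\bar\psi\nab\psi),
\end{equation}
where $n=L^{-3}\sum_{p\in(2\pi/L)\mathbb{Z}^3}\alpha_0(p)^2$. In the ground state $\psi\equiv1$. We write $\Psi_\Gamma(x)=\psi(Lx)$, and $JU=\hal\curl\im(\bar U\nab U)$ for the Jacobian of a map $U:\T\to\mathbb{C}$.

Let $\cC_t\subset\T$, $t\in[0,T_*]$, be a finite union of disjoint embedded closed curves, whose arclength parametrizations are smooth solutions of the binormal flow
\begin{equation}\label{bf}
\partial_tc=\partial_sc\times\partial_s^2c .
\end{equation}
The total length $|\cC|$ is constant in time. We denote by $\tau$ the unit tangent, and by $\mathbf c_t$ the vector measure $\tau\,d\mathcal H^1$ on $\cC_t$. A family of solutions $\Gamma_L$ of \eqref{bdg} is called \emph{well-prepared} if, as $L\to\infty$,
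\begin{equation}\label{wp}
\left\{\begin{array}{l}
\curl\mathbf j_{\Gamma_L(0)}\to\pi\rho\,\mathbf c_0\quad\text{in }\mathcal D'(\T),\\[2mm]
\cE(\Gamma_L(0))\le\big(\frac{\pi\rho}{2}|\cC|+o(1)\big)L\log L .
\end{array}\right.
\end{equation}

\begin{thm}\label{main}
Assume {\rm(S)}, let $\cC_t$ be as above, and let $\Gamma_L$ be well-prepared solutions of \eqref{bdg}. Then as $L\to\infty$, uniformly for $t\in[0,T_*]$,
\begin{equation}\label{law}
\curl\mathbf j_{\Gamma_L(t)}\to\pi\rho\,\mathbf c_t
\quad\text{and}\quad
J\Psi_{\Gamma_L(t)}\to\pi\,\mathbf c_t\qquad\text{in }\mathcal D'(\T).
\end{equation}
Moreover, uniformly in $t$ and in the Hilbert--Schmidt norm,
\begin{equation}\label{local_eq}
\big\|\gamma-\big(\gamma_0(p)-\nab\gamma_0(p)\cdot j\big)\big\|_2^2
+\big\|\alpha-\big(\alpha_0(p)-\nab\alpha_0(p)\cdot j\big)\psi\big\|_2^2=o(L\log L).
\end{equation}
\end{thm}

\begin{remark}\mbox{}
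\begin{enumerate}
\item The first condition in \eqref{wp} forces $\cC_0$ to be null-homologous in $\T$. For every such $\cC_0$ well-prepared data exist (Proposition \ref{prop_data}). The constant in the second condition is the smallest possible (Proposition \ref{prop_compact}).
\item Nothing is assumed about the core, and the state need not be pure. The data may contain sound waves, broken pairs and excited core states of any total energy $o(L\log L)$.
\item By \eqref{local_eq}, the gas stays close to a ground state that is locally boosted by $j$. No energy of order $L\log L$ is transferred to broken pairs.
\item We obtain no rate of convergence, and we make no claim beyond the first self-contact of the curves.
\end{enumerate}
\end{remark}

In our units $\hbar=1$ and the fermions have mass $m=1/2$. The velocity field $2\mathbf j/\rho$ therefore has circulation $2\pi=2\pi\hbar/(2m)$, the quantum associated with pairs. In microscopic units, \eqref{law} says that the line moves along its binormal with speed $\frac{\hbar}{4m}\log L$ times its curvature. This is the classical local induction law. It does not depend on $V$ or $\mu$, and it contains no drag.

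\subsection{Method of the proof}

We compare the conserved energy with the momentum tested against a field $Y=\curl X$, where $X$ extends the tangent of $\cC_t$. The difference is an excess energy, which a priori may become as large as the vortex energy. As in Serfaty--Tice \cite{st}, we split the energy and the stress into a vortex part and a remainder, bound the remaining stress by the remaining energy, and eliminate both by Gronwall's lemma. Three difficulties arise.

First, the vortex part has to be extracted from an operator. We write $\cE$ as a sum of squares, a zero temperature form of the identities in \cite{fhss,hainzl_schlein,hs_review}. We then show that the symmetry of $\alpha$ and the constraint $0\le\Gamma\le1$ determine the parts of $\gamma$ and $\alpha$ which are odd in $p$: in a weak sense they are those of a boosted ground state. The small and slowly varying part $a$ of $j$ is isolated by Lipschitz truncation, as in \cite{af,fmp}. By parity, the rest of the state decouples from $a$.

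Second, the stress is not bounded by the energy. It contains a term that is linear in $\Gamma-\Gamma_0$ and describes the resistance of the Cooper pairs to shear. The a priori bound for this term exceeds the size of the vortex stress by a factor of almost $L$. We show that it is a time derivative up to admissible errors. For this we add to the momentum a gauge invariant quadratic functional of $\alpha$, built from Kato's adiabatic generator \cite{kato} for the sheared ground states.

Third, the product estimate of Sandier--Serfaty \cite{ss} does not force $a\otimes a$ to be isotropic in the planes normal to the line. We need a field $X$ for which such anisotropy is harmless. It is obtained by adding a curvature term to the field of Jerrard--Smets \cite{jsmets}.

Section \ref{sec2} contains the algebraic identities and Section \ref{sec3} the a priori estimates. The energy is split in Section \ref{sec4}. Section \ref{sec5} treats the stress, the vorticity and the initial data. Theorem \ref{main} is proved in Section \ref{sec6}.

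\section{Reformulating the energy}\label{sec2}

\subsection{Notation and the Cauchy problem}

Throughout, $L$ is large and
\[
M=(L\log L)^{1/2},\qquad \kappa=(\log\log L)^{-1/2},\qquad\text{so that } L^{1/2}\le\kappa M .
\]
A symbol $f$ is identified with the multiplier $f(p)$, and a function $\phi$ on $\Lambda$ with a multiplication operator. Thus $f\phi$ and $\phi f$ are different operators. For a function $\theta$ on $\T$ we also write $\theta$ for the function $\theta(\cdot/L)$ on $\Lambda$. We put $I(f)=(2\pi)^{-3}\int f\,dp$. For Schwartz $f$ we have $L^{-3}\sum_pf(p)=I(f)+O(L^{-\infty})$.

We write $\|\phi\|$ for the norm of $L^2(\Lambda)$. For operators, $Z^t$ is the transpose, $\la Z,Z'\ra=\Tr Z^*Z'$, and $\|Z\|_1$, $\|Z\|_2$ are the trace and Hilbert--Schmidt norms. We also use
\[
\|Z\|_+=\|E^{1/2}Z\|_2,
\]
which is equivalent to $\|Z\|_2+\|pZ\|_2$. The symbols $O_2(\cdot)$ and $O_+(\cdot)$ refer to these norms. Constants never depend on $L$ or on the state. They may depend on $V,\mu,\chi$, on the constant $C_0$ in \eqref{C0} below, on the Schwartz symbols involved, and on finitely many derivatives of the test fields.

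Two representations of an operator $Z$ will be used. Its \emph{fibers} are the functions $Z_y(r)=Z(y+r,y)$. They satisfy $\|Z\|_2^2=\int\|Z_y\|^2dy$, and $(f\phi)_y=\phi(y)\check f$, where $\check f(r)=L^{-3}\sum_pf(p)e^{ip\cdot r}$. Its matrix element between the normalized plane waves of momenta $p$ and $p-k$ is denoted by $\widehat Z(p,k)$. If $\phi=\sum_k\hat\phi_ke^{ik\cdot y}$, then $f\phi$ has matrix elements $f(p)\hat\phi_k$, and $[\phi,f]$ has matrix elements $(f(p-k)-f(p))\hat\phi_k$. Taylor's formula then gives, for Schwartz $f$,
\begin{equation}\label{basic}
\|f\phi\|_+\le C\|\phi\|,\quad
\|[\phi,f]\|_+\le C\|\nab\phi\|,\quad
\|[\phi,f]-i\nab f\cdot\nab\phi\|_+\le C\|\nab^2\phi\| .
\end{equation}

A dot denotes the derivative in microscopic time, $\dot\Gamma=-i[H_\Gamma,\Gamma]$. In components,
\begin{equation}\label{components}
i\dot\gamma=[h,\gamma]+\Delta_\Gamma\bar\alpha-\alpha\bar\Delta_\Gamma,\qquad
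i\dot\alpha=h\alpha+\alpha h+\Delta_\Gamma-\gamma\Delta_\Gamma-\Delta_\Gamma\bar\gamma .
\end{equation}
Every state launches a unique global smooth solution, which remains a state and conserves $\cF$. This is standard \cite{hainzl_schlein,bss}, and on the torus the argument is short. The free flow is unitary on kernels in $H^m(\Lambda^2)$, and $\|ZZ'\|_{H^m}\le C(\|Z\|_{H^m}\|Z'\|_2+\|Z\|_2\|Z'\|_{H^m})$. So a smooth solution exists as long as $\|\gamma\|_2+\|\alpha\|_2$ stays finite. It evolves by unitary conjugation, which preserves $0\le\Gamma\le1$. Hence $\|\gamma\|_2^2+\|\alpha\|_2^2\le\Tr\gamma$, and $\Tr\gamma$ is conserved.

\subsection{The ground state}

We let $K$ act on symbols, by $Kf=Ef+(2\pi)^{-3}\hat V*f$ with $\hat V(p)=\int Ve^{-ip\cdot r}dr$. Under (S) the symbols $\alpha_0$, $\gamma_0$ and $E-h$ are Schwartz functions, and
\begin{equation}\label{alg}
h=E(1-2\gamma_0),\qquad (1-2\gamma_0)^2+4\alpha_0^2=1,\qquad 2\alpha_0\nab\alpha_0=(1-2\gamma_0)\nab\gamma_0 .
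\end{equation}
The next lemma is essentially known \cite{hhss,hs_gap}. We include a proof in the form that we need.

\begin{lem}\label{lem_S}
The conditions \eqref{examples} imply {\rm(S)}.
\end{lem}

\begin{proof}
Let $W=-(2\pi)^{-3}\hat V\ge0$. The gap equation reads $\Delta=\Phi(\Delta)$, where $\Phi(\Delta)=W*(\Delta/\sqrt{h^2+\Delta^2})$. On nonnegative functions $\Phi$ is monotone and bounded by $\int W$.

There is a radial $\Delta_1\ge0$, $\Delta_1\not\equiv0$, with $\Phi(\Delta_1)\ge\Delta_1$. If $\mu>0$, take a small constant $\eta$ times the indicator function of a thin shell around $\{h=0\}$. Since $W(0)>0$, we have $\Phi(\Delta_1)\ge c\,\eta\log(1/\eta)$ on the shell. If $\mu\le0$, the bottom $e_0<\mu$ of the spectrum of $p^2+V$ is an eigenvalue. As $W\ge0$, there is a radial $f\ge0$, $f\not\equiv0$, with $(p^2-e_0)f=W*f$. Take $\Delta_1=\eta W*f$. For small $\eta$ we have $h^2+\Delta_1^2\le(p^2-e_0)^2$, whence $\Phi(\Delta_1)\ge\eta W*f$.

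The iterates of $\Delta_1$ under $\Phi$ increase to a bounded radial fixed point $\Delta$. It is smooth, and it is everywhere positive because $W>0$ near the origin. Each use of the equation gains two powers of decay, and derivatives can be put on $W$. So $\Delta$ is a Schwartz function. Finally $E\alpha_0=W*\alpha_0$ gives
\[
\int\bar f\,Kf=\frac12\iint W(p-p')\,\alpha_0(p)\alpha_0(p')\Big|\frac{f(p)}{\alpha_0(p)}-\frac{f(p')}{\alpha_0(p')}\Big|^2dp\,dp' ,
\]
which vanishes only for multiples of $\alpha_0$.
\end{proof}

Fix a basis $S_1,\dots,S_5$ of the real symmetric traceless $3\times3$ matrices. For a symbol $f$ put $f^\nu=S_\nu p\cdot\nab f$. Let $K^\nu=E^\nu(p)-S_\nu r\cdot\nab V(r)$, again regarded as acting on symbols. The following identities express Galilean invariance.

\begin{lem}\label{lem_stiff}
We have $K^\nu\alpha_0=-K\alpha_0^\nu$. For $z\in\R^3$ and $\partial=z\cdot\nab_p$,
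\begin{gather}
I\big(E(\partial\gamma_0)^2+\partial\alpha_0\,K\partial\alpha_0\big)=\rho|z|^2,\label{stiff1}\\
I\big(E^\nu(\partial\gamma_0)^2+2E\,\partial\gamma_0\,\partial\gamma_0^\nu+\partial\alpha_0\,K^\nu\partial\alpha_0+2\,\partial\alpha_0\,K\partial\alpha_0^\nu\big)=2\rho\,S_\nu z\cdot z.\label{stiff2}
\end{gather}
\end{lem}

\begin{proof}
Differentiating $K\alpha_0=0$ in $p$ gives $K\partial\alpha_0=-(\partial E)\alpha_0$. By \eqref{alg}, the left side of \eqref{stiff1} equals
\[
I\big(\partial\gamma_0\,[E\partial\gamma_0-\hal(1-2\gamma_0)\partial E]\big)=-\hal I(\partial\gamma_0\,\partial h)=\hal I(\gamma_0\,\partial^2h)=\rho|z|^2 .
\]
Now replace each of the symbols $h,E,\gamma_0,\alpha_0$ by its composition with $e^{sS_\nu}$, and $V$ by $V(e^{-sS_\nu}\cdot)$. This change of variables preserves volume, the gap equation and \eqref{alg}. The same computation then gives $\rho|e^{sS_\nu}z|^2$. Differentiating this identity and the gap equation at $s=0$ proves the other two claims.
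\end{proof}

\subsection{A sum of squares}

Let $\cK$ be the map on kernels given by $(\cK Z)(x,y)=(EZ)(x,y)+V_L(x-y)Z(x,y)$. It acts on each fiber as $E(p)+V_L$. For Schwartz $f$,
\begin{equation}\label{Kf}
\cK(f\phi)=(Kf)\phi+O_2(L^{-\infty}\|\phi\|).
\end{equation}
For a state $\Gamma$ we write
\[
q=\gamma-\gamma_0,\qquad\Sigma=\Gamma-\Gamma^2\ge0,\qquad\sigma=\gamma-\gamma^2-\alpha\bar\alpha .
\]
The diagonal blocks of $\Sigma$ are $\sigma$ and $\bar\sigma$, so $\Tr E\Sigma=2\Tr E\sigma$.

\begin{lem}\label{lem_squares}
For any self-adjoint $\gamma$ and symmetric $\alpha$ with smooth kernels,
\begin{equation}\label{squares}
\cE(\Gamma)=\|q\|_+^2+\la\alpha,\cK\alpha\ra+\Tr E\sigma+c_L ,
\end{equation}
where $c_L=O(L^{-\infty})$ is a constant. If all fibers of $Z$ are orthogonal to $\check\alpha_0$, then
\begin{equation}\label{gap}
\la Z,\cK Z\ra\ge c\|Z\|_+^2 .
\end{equation}
\end{lem}

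\begin{proof}
By \eqref{alg} and cyclicity, $\Tr h\gamma=\Tr E(q^2+\gamma-\gamma^2-\gamma_0^2)$. Inserting $\gamma-\gamma^2=\sigma+\alpha\alpha^*$ gives \eqref{squares}, with $c_L=-\la\alpha_0,\cK\alpha_0\ra$.

For \eqref{gap}, let $g\in L^2(\Lambda)$ be a smooth unit vector orthogonal to $\check\alpha_0$. Take a partition $\zeta_1^2+\zeta_2^2=1$ with $|\nab\zeta_i|\le C/L$, where $\zeta_1=1$ on $B_{L/8}$ and $\zeta_1=0$ outside $B_{L/4}$. Since $E-h$ is a Schwartz function, localizing the form of $E+V_L$ costs $o(1)$. The part $\zeta_2g$ contributes at least $(\min E)\|\zeta_2g\|^2-o(1)$. The part $\zeta_1g$ can be regarded as a function on $\R^3$, and its projection on $\ker K$ is $o(1)$. The essential spectrum of $K$ starts at $\min E>0$, so this part contributes at least $c\|\zeta_1g\|^2-o(1)$. Thus the form is at least $c/2$ on $g$. As $V_L$ is bounded, \eqref{gap} follows.
\end{proof}

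\subsection{Boosted symbols}

Let $\psi$ be a smooth bounded function on $\Lambda$, and $a$ a smooth bounded real vector field. Consider $2\times2$ matrix symbols $f$ whose entries are even Schwartz functions, up to constants on the diagonal. We define
\[
\Op f=\begin{pmatrix}
f_{11}-\nab f_{11}\cdot a&(f_{12}-\nab f_{12}\cdot a)\psi\\
(f_{21}+\nab f_{21}\cdot a)\bar\psi&f_{22}+\nab f_{22}\cdot a
\end{pmatrix}.
\]
When $\psi=e^{2i\phi}$ and $a=\nab\phi$, this is the gauge transform of $f$ by $e^{i\phi}$, expanded to first order in $a$. Put $\psi_{11}=\psi_{22}=1$, $\psi_{12}=\psi$, $\psi_{21}=\bar\psi$, and
\begin{gather*}
C_1(g)=[\psi,g]+2\nab g\cdot a\psi,\qquad C_2(g)=[\bar\psi,g]-2\nab g\cdot a\bar\psi,\\
\cR(a)=\|\nab a\|+\big\|\,|a|\,\big(|a|+|\nab\psi|+\big|1-|\psi|^2\big|\big)\big\| .
\end{gather*}
By \eqref{basic},
\begin{equation}\label{Cbound}
\|C_m(g)\|_+\le C\big(\|\nab\psi-2ia\psi\|+\|\nab^2\psi\|\big).
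\end{equation}

\begin{lem}\label{lem_product}
For $m,m'\in\{1,2\}$ and $l=3-m$,
\[
\big(\Op f\Op g-\Op(fg)\big)_{mm'}=\delta_{mm'}f_{ml}g_{lm}\,(|\psi|^2-1)+f_{ml}\,C_m(g_{lm'})\,\psi_{lm'}+O_+(\cR(a)).
\]
\end{lem}

\begin{proof}
Let $s_1=1$ and $s_2=-1$. For $i=1,2$ we expand
\[
(f_{mi}-s_m\nab f_{mi}\cdot a)\,\psi_{mi}\,(g_{im'}-s_i\nab g_{im'}\cdot a)\,\psi_{im'} .
\]
In the terms containing $a$ we move all functions to the right and replace $\psi_{mi}\psi_{im'}$ by $\psi_{mm'}$. We discard the term that is quadratic in $a$. By \eqref{basic} and the identity $[\psi,g]a=[\psi a,g]-\psi[a,g]$, these steps cost $O_+(\cR(a))$.

In the term without $a$ there is nothing to move when $i=m$. When $i=l$ we use
\[
\psi_{ml}\,g_{lm'}=g_{lm'}\psi_{ml}-(s_m-s_l)\nab g_{lm'}\cdot a\psi_{ml}+C_m(g_{lm'}).
\]
In both cases the terms linear in $a$ add up to $-s_m\nab(f_{mi}g_{im'})\cdot a\psi_{mm'}$. Finally $\psi_{ml}\psi_{lm'}-\psi_{mm'}=\delta_{mm'}(|\psi|^2-1)$.
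\end{proof}

\section{A priori estimates}\label{sec3}

From here to the end of Section \ref{sec_vort}, $\Gamma$ is any state with
\begin{equation}\label{C0}
\cE(\Gamma)\le C_0M^2 ,
\end{equation}
and $\psi_1,\psi,j$ are given by \eqref{psi}. Since $\|\alpha\|_2^2\le\Tr\gamma$ and $0\le\gamma\le1$, we have $\cF(\Gamma)\ge\Tr(p^2-C)\gamma\ge\Tr\gamma-CL^3$. Hence $\|\alpha\|_2+\|\psi_1\|\le CL^{3/2}$.

The function $\psi$ and all its derivatives are bounded. Indeed, for Schwartz $f$,
\begin{equation}\label{tracebound}
\Big|\int\chi(y-x)\,(f\alpha)(x,x)\,dx\Big|\le\|\chi(y-\cdot)f\|_1\le C .
\end{equation}
For the last bound, take a cutoff $\tilde\chi$ equal to one on the support of $\chi$. Then $\chi f$ is the product of $\tilde\chi(1+p^2)^{-1}$ and $(1+p^2)\chi f$, both bounded in the Hilbert--Schmidt norm. The same argument applies to derivatives of $\chi$.

For a smooth real field $a$ with $|a|\le1$, define
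\begin{equation}\label{wxi}
w=q+\nab\gamma_0\cdot a,\qquad\xi=\alpha-\alpha_0\psi_1+\nab\alpha_0\cdot a\psi,\qquad
\cN(a)^2=\|w\|_+^2+\|\xi\|_+^2+\Tr E\sigma .
\end{equation}
The fibers of $\xi$ are orthogonal to $\check\alpha_0$, by the definition of $\psi_1$ and by parity. Lemma \ref{lem_squares} and \eqref{Kf} therefore give $\cN(0)\le CM$.

\begin{lem}\label{lem_bounds}
We have
\[
\|\psi-\psi_1\|+\|\nab\psi-2ia\psi\|+\|\nab^2\psi\|+\|1-|\psi|^2\|+\|\Gamma-\Op\Gamma_0\|_+\le C\big(\cN(a)+\cR(a)\big).
\]
In particular, for $a=0$ the left side is at most $CM$.
\end{lem}

\begin{proof}
Let $v=2ia\psi$, so that $\|\nab v\|\le C\cR(a)$ and $\alpha=\alpha_0\psi_1+\frac i2\nab\alpha_0\cdot v+\xi$. For functions of $p$ write $|f|_*^2=L^{-3}\sum_p|f(p)|^2$, and put $\eta_k=|\widehat\xi(\cdot,k)|_*+|k||\hat v_k|$. The symmetry of $\alpha$ reads $\widehat\alpha(p,k)=\widehat\alpha(k-p,k)$. It implies
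\begin{equation}\label{sym}
\big|\big(\alpha_0-\alpha_0(\cdot-k)\big)\hat\psi_{1,k}+i\nab\alpha_0\cdot\hat v_k\big|_*\le C\eta_k .
\end{equation}
Now $|\alpha_0-\alpha_0(\cdot-k)|_*=\|(1-e^{ik\cdot r})\check\alpha_0\|\ge c\min(1,|k|)$. Multiplying \eqref{sym} by $\min(1,|k|)$ gives
\[
\min(1,|k|^2)\,|\hat\psi_{1,k}|\le C\eta_k .
\]
For $|k|\le1$ we then expand \eqref{sym} in $k$ and obtain $|ik\hat\psi_{1,k}-\hat v_k|\le C\eta_k$. For $|k|\ge1$ we have $|\hat v_k|\le\eta_k$. Since $\hat\chi$ is a Schwartz function with $\hat\chi(k)=1+O(|k|^2)$, Plancherel's identity bounds the first three terms.

Next, with $\xi'=\xi+\alpha_0(\psi_1-\psi)$ and $\Pi=\Op\Gamma_0$,
\begin{equation}\label{W}
W:=\Gamma-\Pi=\begin{pmatrix}w&\xi'\\ \bar\xi'&-\bar w\end{pmatrix},
\end{equation}
which bounds the last term. We have $\Pi-\Pi^2=\Sigma-W+\Pi W+W\Gamma$ and $\|\Sigma\|_2^2\le\Tr\Sigma$. So $\|\Pi-\Pi^2\|_2\le C(\cN(a)+\cR(a))$. By Lemma \ref{lem_product} and \eqref{Cbound}, the upper left block of $\Pi-\Pi^2$ equals $\alpha_0^2(1-|\psi|^2)$ up to an error of the same size. This bounds the fourth term.
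\end{proof}

The next lemma identifies the parts of $\gamma$ and $\alpha$ which are odd in $p$. For a smooth complex function $\varphi$ on $\Lambda$ we put
\[
[\varphi]=M^2\|\varphi\|_\infty+M\|\nab\varphi\| .
\]
Note that $[\varphi\psi]+[\varphi\bar\psi]\le C[\varphi]$.

\begin{lem}\label{lem_odd}
Let $f,g$ be Schwartz symbols, with $g$ odd. Then, up to errors $O([\varphi])$,
\begin{align}
\Tr\big(\varphi g[\psi,f]\big)&=-2I(g\nab f)\cdot\int\varphi\psi j,\label{odd1}\\
\Tr(\varphi g\alpha)&=-I(g\nab\alpha_0)\cdot\int\varphi\psi j,\label{odd2}\\
\hal\Tr\big((\varphi g+g\varphi)\gamma\big)&=-I(g\nab\gamma_0)\cdot\int\varphi j.\label{odd3}
\end{align}
The last identity also holds when $g$ is a component of $p$.
\end{lem}

\begin{proof}
We use Lemma \ref{lem_bounds} with $a=0$. From
\[
\nab\psi=2i\psi j+(1-|\psi|^2)\nab\psi+\hal\psi\nab(|\psi|^2-1)
\]
and an integration by parts, $\int\varphi\nab\psi=2i\int\varphi\psi j+O([\varphi])$. Moreover
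\[
\Tr(\varphi g[\psi,f])=\sum_{k,p}\hat\varphi_{-k}\hat\psi_k\,g(p)\big(f(p-k)-f(p)\big)
=iI(g\nab f)\cdot\int\varphi\nab\psi+O(\|\nab\varphi\|\|\nab\psi\|).
\]
This proves \eqref{odd1}. The same identity holds with $\bar\psi$ in place of $\psi$ and $-j$ in place of $j$.

For \eqref{odd2}, let $\alpha'=\alpha-\alpha_0\psi=O_2(M)$. By parity, $\Tr(\varphi g\alpha)=\Tr(\varphi g\alpha')$. Since $g^t=-g$,
\[
\Tr(\varphi g\alpha'^{\,t})=-\Tr(g\varphi\alpha')=-\Tr(\varphi g\alpha')+O([\varphi]).
\]
The symmetry of $\alpha$ gives $\alpha'-\alpha'^{\,t}=[\psi,\alpha_0]$, so \eqref{odd2} follows from \eqref{odd1}.

For \eqref{odd3}, let $\Pi$ and $W$ be as in \eqref{W} with $a=0$. Put $R=1-2\Pi$ and $\Xi=\Pi-\Pi^2$, and let $G=\varphi g$ act on both components. Since $\bar q=q^t$ and $\Tr(\varphi g\gamma_0)=0$, the left side of \eqref{odd3} is $\hal\Tr GW$. We have
\[
\hal(RW+WR)=\Sigma-\Xi+W^2,\qquad R^2=1-4\Xi .
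\]
Multiply the first identity by $RG$ and take the trace. The result is
\[
\Tr GW=-\Tr GR\Xi+\Tr[G,R]\Xi+\Tr RG(\Sigma+W^2)+4\Tr\Xi GW-\hal\Tr R[G,R]W .
\]
All terms on the right except the first are $O([\varphi])$. Indeed $R$ is bounded, $\|\Xi\|_2+\|W\|_+\le CM$, and $\|g\Sigma\|_1\le\|g\Sigma^{1/2}\|_2\|\Sigma^{1/2}\|_2\le CM^2$. Also $M\|[G,R]\|_2\le C[\varphi]$, by \eqref{basic} and
\[
[G,\gamma_0]=[\varphi,\gamma_0]g,\qquad [G,\alpha_0\psi]=\varphi\alpha_0[g,\psi]+[\varphi,\alpha_0]\psi g .
\]
When $g$ is a component of $p$, we use here that $\psi p=p\psi+i\nab\psi$ with $\nab\psi$ bounded.

Lemma \ref{lem_product} gives $\Xi$ exactly, since $\cR(0)=0$. We find that the diagonal blocks of $R\Xi$ add up to
\[
(1-2\gamma_0)\alpha_0\big([\bar\psi,\alpha_0]\psi-[\psi,\alpha_0]\bar\psi\big)
+2\alpha_0\psi\alpha_0[\bar\psi,\gamma_0]-2\alpha_0\bar\psi\alpha_0[\psi,\gamma_0].
\]
Each term has a factor $\alpha_0$ on the left, and $g\alpha_0$ is a Schwartz function in both cases. Under the trace we move the factors $\psi,\bar\psi$ outside the commutators next to $\varphi$, at a cost $O(M^2\|\varphi\|_\infty)$. We then apply \eqref{odd1}, and replace $|\psi|^2$ by $1$ at the same cost. This gives
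\[
\Tr GR\Xi=I\big(g\,[4(1-2\gamma_0)\alpha_0\nab\alpha_0+8\alpha_0^2\nab\gamma_0]\big)\cdot\int\varphi j+O([\varphi]).
\]
By \eqref{alg}, the expression in square brackets is $2\nab\gamma_0$.
\end{proof}

\section{Energy analysis}\label{sec4}

We now choose the field $a$. Let $\mathfrak m$ be the Hardy--Littlewood maximal function of $|\nab\psi|$. Summing over dyadic $\delta$, we have $\sum_\delta\delta^2|\{\mathfrak m>\delta\}|\le C\|\mathfrak m\|^2\le CM^2$. Hence there is
\[
\delta\in[(\log L)^{-3},(\log L)^{-2}]\quad\text{with}\quad\delta^2|\{\mathfrak m>\delta\}|\le C\kappa^2M^2 .
\]
On $\{\mathfrak m\le\delta\}$ the function $\psi$ is $C\delta$-Lipschitz. Let $\tilde\psi$ be a bounded $C\delta$-Lipschitz extension of this restriction to $\Lambda$. Then
\begin{equation}\label{trunc}
\|\nab\tilde\psi\|\le CM,\qquad\|\nab(\psi-\tilde\psi)\|_{L^1}\le C\kappa M^2/\delta,\qquad\|\psi-\tilde\psi\|\le CM/\delta .
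\end{equation}
Let $\chi_\ell=\ell^{-3}\chi(\cdot/\ell)$. By Plancherel's identity, the sum of $\ell^2\|\nab^2(\chi_\ell*\tilde\psi)\|^2$ over dyadic $\ell$ is at most $CM^2$. So there is $\ell\in[1,\log L]$ such that $u=\chi_\ell*\tilde\psi$ satisfies
\begin{equation}\label{moll}
\|\nab^2u\|\le C\kappa M/\ell,\qquad\|u-\tilde\psi\|\le C\ell M .
\end{equation}

We call a smooth function $\varphi$, depending on $L$ and $\Gamma$, \emph{slow} if
\[
\|\varphi\|\le CM,\qquad\|\varphi\|_\infty\le C\delta,\qquad\|\nab\varphi\|\le C\kappa M/\ell .
\]
In that case $[\varphi]\le C\kappa M^2$. The components of $\nab u$ are slow. Since $\delta\le\kappa/\ell$, slow functions remain slow when multiplied by $\psi$, by $\bar\psi$, or by a smooth function on $\T$. We set
\begin{equation}\label{aD}
a=\hal\im(\bar\psi\nab u),\qquad D=\cN(a)+\kappa M ,
\end{equation}
and use this $a$ in $\Op$ and in \eqref{wxi}. Then $a$ is slow, $\cR(a)\le C\kappa M$ and $D\le CM$. All the quantities in Lemma \ref{lem_bounds} are at most $CD$.

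\begin{lem}\label{lem_slow}
For slow $\varphi$ we have $\int\varphi(j-a)=O(\kappa M^2)$. Moreover $\|\nab u-2ia\psi\|=o(M)$ and $\|u-\psi\|\le CM(\log L)^3$.
\end{lem}

\begin{proof}
By \eqref{trunc} and \eqref{moll},
\begin{equation}\label{orth}
\int\varphi\nab(\psi-u)=\int\varphi\nab(\psi-\tilde\psi)-\int(\tilde\psi-u)\nab\varphi=O(\kappa M^2).
\end{equation}
Applying this to $\varphi\bar\psi$ with $\varphi$ real gives the first claim. The field $z=\re(\bar\psi\nab u)$ is slow, so \eqref{orth} also gives
\[
\|z\|^2=\int z\cdot\re(\bar\psi\nab\psi)+O(\kappa M^2)=\hal\int(1-|\psi|^2)\diverge z+O(\kappa M^2)=O(\kappa M^2).
\]
The second claim follows, because $\nab u-2ia\psi=\psi z+(1-|\psi|^2)\nab u$. The third is contained in \eqref{trunc} and \eqref{moll}.
\end{proof}

An operator $Z$, depending on $L$ and $\Gamma$, is called a \emph{remainder} if
\begin{equation}\label{rem}
\|Z\|_+\le CD\qquad\text{and}\qquad\Tr(\varphi gZ)=O(\kappa M^2)
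\end{equation}
for every slow $\varphi$ and every odd Schwartz symbol $g$. We write $Z\equiv Z'$ if $Z-Z'$ is a remainder. For $2\times2$ matrices this is meant blockwise.

\begin{lem}\label{lem_rem}
Let $f$ be an even Schwartz symbol.
\begin{enumerate}
\item Every operator that is $O_+(\kappa M)$ is a remainder. If $\|\phi\|\le CD$ then $f\phi\equiv0$. If also $\|\nab\phi\|\le CD$ then $\phi f\equiv0$.
\item Remainders are stable under complex conjugation. They are stable under multiplication on either side by $f$, $\psi$, $\bar\psi$, smooth functions on $\T$, and blocks of the operators $\Op(\cdot)$. If $Z,Z'\equiv0$ and $Z'$ is bounded in operator norm, then $ZZ'\equiv0$.
\item The operators $w$, $\xi$, $C_1(f)$, $C_2(f)$ are remainders. For matrix symbols $f_1,f_2$,
\[
\Gamma\equiv\Op\Gamma_0,\qquad\Op f_1\Op f_2\equiv\Op(f_1f_2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion of item 1 follows from $\|\varphi g\|_2\le CM$. Since $gf$ is odd, $\Tr(\varphi gf\phi)=0$. For the same reason $\Tr(\varphi g\phi f)=\Tr([f,\varphi]g\phi)$, which is $O(\kappa M^2)$. The norm bounds come from \eqref{basic}.

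In item 2 the norm bounds are clear, since the functions involved are bounded together with their gradients. Stability under conjugation is also clear. If $\theta$ is one of these functions, then
\begin{gather*}
\Tr(\varphi gZ\theta)=\Tr(\theta\varphi gZ),\qquad
\Tr(\varphi g\theta Z)=\Tr(\varphi\theta gZ)+\Tr(\varphi[g,\theta]Z),\\
\Tr(\varphi gZf)=\Tr(\varphi fgZ)+\Tr([f,\varphi]gZ).
\end{gather*}
All terms on the right are $O(\kappa M^2)$, and so is $\Tr(\varphi gfZ)$. The terms of $\Op(\cdot)$ that contain $a$ produce operators that are $O_+(\delta M)$. Finally $|\Tr(\varphi gZZ')|\le C\delta M^2$.

For item 3, the norm bounds hold by \eqref{aD} and \eqref{Cbound}. The trace bounds for $w$, $\xi$ and $C_1(f)$ follow from \eqref{odd3}, \eqref{odd2} and \eqref{odd1}, in which Lemma \ref{lem_slow} lets us replace $j$ by $a$. For $w$ we also use $\Tr([\varphi,g]q)=O(\kappa M^2)$. Conjugation gives $C_2(f)\equiv0$. The last two relations now follow from \eqref{W} and Lemma \ref{lem_product}.
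\end{proof}

The purpose of this definition is that remainders decouple from the superflow in every quadratic form that we shall meet.

\begin{lem}\label{lem_pair}
Let $\mathcal A$ be a symmetric linear map on kernels with $|\la Z,\mathcal AZ'\ra|\le C\|Z\|_+\|Z'\|_+$. Suppose that, for odd Schwartz $g$ and slow $\varphi$,
\[
\mathcal A(g\varphi)=\sum_\nu(A_\nu g)\,\theta_\nu\varphi+O_2(\kappa M),
\]
where the sum is finite, the $\theta_\nu$ are smooth functions on $\T$, and the $A_\nu$ are fixed maps preserving odd Schwartz functions. Let $Z=\sum_ig_i\varphi_i+Z_1$ and $Z'=\sum_lg'_l\varphi'_l+Z_1'$, with finitely many odd Schwartz symbols and slow functions, and with remainders $Z_1,Z_1'$. Then
\[
\la Z,\mathcal AZ'\ra=\sum_{i,l,\nu}I(\bar g_i\,A_\nu g'_l)\int\theta_\nu\bar\varphi_i\varphi'_l+\la Z_1,\mathcal AZ_1'\ra+O(\kappa M^2).
\]
\end{lem}

\begin{proof}
In the cross terms we let $\mathcal A$ act on the factor that is not a remainder. Up to $O(\kappa M^2)$ we obtain traces of the form \eqref{rem}, or their conjugates. The main term is computed on the fibers.
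\end{proof}

\begin{prop}\label{prop_energy}
There is $c>0$ such that $\ \cE(\Gamma)\ge\rho\|a\|^2+cD^2-C\kappa M^2$.
\end{prop}

\begin{proof}
By \eqref{Kf} we may replace $\alpha$ in \eqref{squares} by $\alpha-\alpha_0\psi_1=-\nab\alpha_0\cdot a\psi+\xi$. Also $q=-\nab\gamma_0\cdot a+w$. We apply Lemma \ref{lem_pair} to $E$ and to $\cK$, and note that $\int|a|^2\,|1-|\psi|^2|\le C\delta M^2$. By \eqref{stiff1},
\[
\cE(\Gamma)=\rho\|a\|^2+\|w\|_+^2+\la\xi,\cK\xi\ra+\Tr E\sigma+O(\kappa M^2).
\]
It remains to use \eqref{gap}.
\end{proof}

\section{Convergence results}\label{sec5}

\subsection{Corrected momentum and stress}

Let $X$ be a smooth real vector field on $\T$, and let $Y=\curl X$. Let $S$ be the symmetric part of the gradient of $Y$, computed on $\T$. It is traceless, so $S=\sum_\nu\theta_\nu S_\nu$, where the $\theta_\nu$ are smooth real functions with mean zero. Define the real even Schwartz symbols
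\[
b_\nu=(1-2\gamma_0)\alpha_0^\nu+2\alpha_0\gamma_0^\nu,\qquad
\mathsf b_\nu=\begin{pmatrix}0&b_\nu\\-b_\nu&0\end{pmatrix}.
\]
By \eqref{alg}, $2b_\nu\alpha_0=\gamma_0^\nu$ and $(1-2\gamma_0)b_\nu=\alpha_0^\nu$. Since $S_\nu$ is traceless, $I(\gamma_0^\nu)=0$. Therefore
\begin{equation}\label{kato}
[\mathsf b_\nu,\Gamma_0]=\Gamma_0^\nu,\qquad I(b_\nu\alpha_0)=0 .
\end{equation}
Let $\omega_\nu$ be the convolution of $\chi$ with the function $y\mapsto(b_\nu\alpha)(y,y)$. It is bounded, by \eqref{tracebound}. Inserting $\alpha=\alpha_0\psi_1-\nab\alpha_0\cdot a\psi+\xi$ and using \eqref{kato} and parity, we get
\begin{equation}\label{omega}
\|\omega_\nu\|\le CD .
\end{equation}
The momentum and its correction are
\[
P_X=\Tr(Y\cdot p\,\gamma),\qquad B_X=-\sum_\nu\im\int_\Lambda\theta_\nu\,\bar\psi\,\omega_\nu .
\]
Both are real and linear in $X$. They do not involve $a$, so they are differentiable along \eqref{bdg}. The following proposition is the main estimate of the paper.

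\begin{prop}\label{prop_stress}
We have
\[
L\dot P_X+\dot B_X=2\rho\int_\Lambda Sa\cdot a+O(D^2+\kappa M^2).
\]
\end{prop}

\begin{proof}
Put $\alpha'=\alpha-\alpha_0\psi$. By Lemma \ref{lem_rem},
\begin{equation}\label{qa}
q\equiv-\nab\gamma_0\cdot a,\qquad\alpha'\equiv-\nab\alpha_0\cdot a\psi .
\end{equation}

\emph{Step 1: the momentum.} Since $Y$ is divergence free, \eqref{components} gives
\[
L\dot P_X=\Tr T_0\gamma+\iint V_Y|\alpha|^2,
\]
where $T_0=2\,p\cdot Sp$ and $V_Y(x,y)=-L\,(Y(x)-Y(y))\cdot\nab V_L(x-y)$ on $\Lambda^2$. Define
\[
T=T_0+\frac12\sum_\nu\big(\theta_\nu(E-h)^\nu+(E-h)^\nu\theta_\nu\big),\qquad\cK_YZ=TZ+V_YZ,
\]
where $V_Y$ multiplies kernels pointwise. Both maps are symmetric, and they are bounded as forms with respect to $\|\cdot\|_+$.

On the fiber at $y$ we freeze the coefficients at $y$. We use $h^\nu=2S_\nu p\cdot p$, the bounds $|\nab\theta_\nu|\le C/L$, and the fact that $\nab V(r)$ is parallel to $r$. For Schwartz $f$ this gives
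\begin{equation}\label{freeze}
Tf=\sum_\nu(E^\nu f)\theta_\nu+Z,\qquad\cK_Yf=\sum_\nu(K^\nu f)\theta_\nu+Z',\qquad\sup_y\big(\|Z_y\|+\|Z'_y\|\big)\le\frac CL .
\end{equation}
After multiplication on the right by a bounded function, these errors are $O_2(L^{1/2})$. In particular Lemma \ref{lem_pair} applies to $T$ and $\cK_Y$. Since the $\theta_\nu$ have mean zero, $\Tr T_0f=\Tr Tf=0$. Also $\int V_Y(y+r,y)\,dy=0$ for every $r$.

The definition of $\sigma$ can be written as $q-\gamma_0q-q\gamma_0=q^2+\sigma+\alpha\alpha^*-\alpha_0^2$. Hence
\[
\Tr(T-T\gamma_0-\gamma_0T)q=\la q,Tq\ra+\Tr T\sigma+\la\alpha,T\alpha\ra .
\]
As $E-h=2E\gamma_0$, we get from \eqref{freeze} and \eqref{basic} that
\[
T-T\gamma_0-\gamma_0T=T_0+2\sum_\nu E\gamma_0^\nu\theta_\nu+O_2(L^{1/2}).
\]
Since $|\Tr T\sigma|\le CD^2$, it follows that
\[
L\dot P_X=\la q,Tq\ra+\la\alpha,\cK_Y\alpha\ra-2\re\sum_\nu\la q,E\gamma_0^\nu\theta_\nu\ra+O(D^2+\kappa M^2).
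\]

We now insert $\alpha=\alpha_0\psi+\alpha'$. We have $\la\alpha_0\psi,\cK_Y(\alpha_0\psi)\ra=\int F|\psi|^2$, where $F(y)$ is the inner product of $\check\alpha_0$ with the fiber of $\cK_Y\alpha_0$ at $y$. By the remarks after \eqref{freeze}, $\int F=0$. By Lemma \ref{lem_stiff}, $I(\alpha_0K^\nu\alpha_0)=0$, so \eqref{freeze} gives $|F|\le C/L$. Thus
\[
\int F|\psi|^2=\int F(|\psi|^2-1)=O(L^{1/2}M).
\]
For the cross term, \eqref{freeze}, \eqref{Kf} and Lemma \ref{lem_stiff} give $\cK_Y(\alpha_0\psi)=-\sum_\nu\cK(\alpha_0^\nu\psi\theta_\nu)+O_2(L^{1/2})$. Altogether,
\begin{multline}\label{Pdot}
L\dot P_X=\la q,Tq\ra+\la\alpha',\cK_Y\alpha'\ra\\
-2\re\sum_\nu\Big(\la q,E\gamma_0^\nu\theta_\nu\ra+\la\alpha',\cK(\alpha_0^\nu\psi\theta_\nu)\ra\Big)+O(D^2+\kappa M^2).
\end{multline}
The sum in the second line is the linear shear stress. We only know that it is $O(L^{3/2}M)$.

\emph{Step 2: the correction.} Let $\beta=\hal(\beta_0+\beta_0^t)$, where
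\[
\beta_0=\sum_\nu\Big(b_\nu\,\big(\chi*(\theta_\nu\psi)\big)-n^{-1}\alpha_0\,\big(\chi*(\theta_\nu\omega_\nu)\big)\Big).
\]
The operator $E^{1/2}\beta$ is bounded, because the functions in $\beta_0$ are bounded together with their gradients. Differentiating the definition of $B_X$ gives $\dot B_X=\re\la\beta,i\dot\alpha\ra$. By \eqref{components} this equals $\Tr h\gamma_1+\re\la\alpha_1,\Delta_\Gamma\ra$, where
\[
\gamma_1=\beta\bar\alpha+\alpha\bar\beta,\qquad\alpha_1=\beta-\gamma\beta-\beta\bar\gamma .
\]
These are the two upper blocks of $[\mathsf A,\Gamma]$, with
\[
\mathsf A=\begin{pmatrix}0&\beta\\-\bar\beta&0\end{pmatrix}.
\]
So $\dot B_X$ is the derivative of $\cF$ in the direction $[\mathsf A,\Gamma]$. We compute this derivative from \eqref{squares}. The derivative of $\Sigma$ in that direction is $[\mathsf A,\Sigma]$, so the derivative of $\Tr E\sigma$ is $2\re\Tr E\beta\Sigma_{21}$. This is at most $C\|\Sigma E^{1/2}\|_1\le C\Tr E\Sigma\le CD^2$ in absolute value. Using \eqref{Kf} to replace $\alpha$ by $\alpha'$, we obtain
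\begin{equation}\label{Bdot}
\dot B_X=2\re\la q,E\gamma_1\ra+2\re\la\alpha',\cK\alpha_1\ra+O(D^2).
\end{equation}

\emph{Step 3: cancellation.} The $H^1$ norm of $\chi*(\theta_\nu\psi)-\theta_\nu\psi$ is at most $C\|\nab^2(\theta_\nu\psi)\|\le CD$. The $H^1$ norm of $\chi*(\theta_\nu\omega_\nu)$ is at most $CD$, by \eqref{omega}. Commuting $\theta_\nu$ with a Schwartz symbol costs $O_+(L^{1/2})$. Lemma \ref{lem_rem} therefore gives
\[
\beta\equiv\frac12\sum_\nu(b_\nu\psi+\psi b_\nu)\theta_\nu\equiv\sum_\nu(b_\nu-\nab b_\nu\cdot a)\psi\theta_\nu ,
\]
that is, $\mathsf A\equiv\sum_\nu\Op(\mathsf b_\nu)\theta_\nu$. Both sides of this relation, and both sides of $\Gamma\equiv\Op\Gamma_0$, are bounded operators. By Lemma \ref{lem_rem} we may multiply the two relations in either order. With \eqref{kato} we get $[\mathsf A,\Gamma]\equiv\sum_\nu\Op(\Gamma_0^\nu)\theta_\nu$. In other words,
\begin{equation}\label{g2}
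\gamma_2:=\gamma_1-\sum_\nu\gamma_0^\nu\theta_\nu\equiv-\sum_\nu\nab\gamma_0^\nu\cdot a\theta_\nu,\qquad
\alpha_2:=\alpha_1-\sum_\nu\alpha_0^\nu\psi\theta_\nu\equiv-\sum_\nu\nab\alpha_0^\nu\cdot a\psi\theta_\nu .
\end{equation}
When \eqref{Pdot} and \eqref{Bdot} are added, the linear terms cancel:
\[
L\dot P_X+\dot B_X=\la q,Tq\ra+2\re\la q,E\gamma_2\ra+\la\alpha',\cK_Y\alpha'\ra+2\re\la\alpha',\cK\alpha_2\ra+O(D^2+\kappa M^2).
\]
By \eqref{qa} and \eqref{g2}, Lemma \ref{lem_pair} applies to each of the four pairings. The pairings of two remainders are $O(D^2)$. In the main terms we replace $|\psi|^2$ by $1$, at a cost $O(\delta M^2)$. They then add up to the sum over $\nu$ of the integral of $\theta_\nu$ times the left side of \eqref{stiff2}, taken at $z=a(y)$. This is $2\rho\int Sa\cdot a$.
\end{proof}

\subsection{Vorticity}\label{sec_vort}

We use the following two facts about the Ginzburg--Landau energy. The first is due to Jerrard--Soner \cite{jsoner}, see also \cite{abo}. The second is the product estimate \cite[Theorem 1]{ss}. Both are local, so they hold on $\T$.

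\begin{thm}\label{thm_gl}
Let $\varepsilon\to0$ along a sequence, and let $U_\varepsilon:\T\to\mathbb{C}$ satisfy
\[
\int_\T|\nab U_\varepsilon|^2+\varepsilon^{-2}(1-|U_\varepsilon|^2)^2\le C|\log\varepsilon| .
\]
\begin{enumerate}
\item Along a subsequence, $JU_\varepsilon\to\pi\mathbf m$ in the dual of $C^{0,1}(\T)$. Here $\mathbf m$ is the vector measure of an integer multiplicity rectifiable $1$-current without boundary.
\item For continuous vector fields $e,f$ supported in a small ball,
\[
\liminf\frac{\|e\cdot\nab U_\varepsilon\|_{L^2}\|f\cdot\nab U_\varepsilon\|_{L^2}}{|\log\varepsilon|}\ge\pi\Big|\int(e\times f)\cdot d\mathbf m\Big| .
\]
\end{enumerate}
\end{thm}

We normalize the energy and the corrected momentum by
\[
\mathsf e(\Gamma)=\frac{2\,\cE(\Gamma)}{\pi\rho M^2},\qquad\cP_X(\Gamma)=\frac{P_X+L^{-1}B_X}{\pi\rho L^2}.
\]
Propositions \ref{prop_energy} and \ref{prop_stress} then read, for fixed $X$ and along solutions of \eqref{bdg},
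\begin{align}
\mathsf e&\ge\frac{4}{\pi M^2}\int_\Lambda\frac{|a|^2}2+c\frac{D^2}{M^2}-o(1),\label{e_norm}\\
\frac d{dt}\cP_X&=\frac{4}{\pi M^2}\int_\Lambda Sa\cdot a+O\Big(\frac{D^2}{M^2}\Big)+o(1).\label{P_norm}
\end{align}

\begin{prop}\label{prop_compact}
Consider states satisfying \eqref{C0}, along a sequence $L\to\infty$. Uniformly for $X$ in bounded subsets of $C^\infty(\T)$,
\begin{equation}\label{same}
\cP_X=\frac1{\pi\rho}\int_\T X\cdot\curl\mathbf j_\Gamma+o(1)=\frac1\pi\int_\T X\cdot J\Psi_\Gamma+o(1).
\end{equation}
Along a subsequence these quantities converge, with the same uniformity, to $\int X\cdot d\mathbf m$, with $\mathbf m$ as in Theorem \ref{thm_gl}. Suppose that $A$ is a continuous field of positive definite symmetric matrices on $\T$, and $Q$ a continuous vector field, with
\begin{equation}\label{AQ}
Q\cdot(e\times f)\le Ae\cdot e+Af\cdot f\qquad\text{for all }e,f\in\R^3 .
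\end{equation}
Then
\begin{equation}\label{lower}
\liminf\frac4{\pi M^2}\int_\Lambda Aa\cdot a\ge\int Q\cdot d\mathbf m .
\end{equation}
In particular $\liminf\,(\mathsf e-cD^2/M^2)\ge|\mathbf m|(\T)$.
\end{prop}

\begin{proof}
By \eqref{omega}, $|B_X|\le CL^{3/2}M=o(L^3)$. By definition, $P_X=L^2\int_\T Y\cdot\mathbf j_\Gamma$. Applying \eqref{odd3} to the components of $p$ gives $P_X=\rho\int_\Lambda Y\cdot j+O(M^2)$. This proves \eqref{same}.

Since $Y$ is divergence free, any two smooth functions on $\Lambda$ satisfy
\begin{equation}\label{jacdiff}
\int Y\cdot\im(\bar\phi_1\nab\phi_1-\bar\phi_2\nab\phi_2)=\int Y\cdot\im\big(\overline{(\phi_1-\phi_2)}\,\nab(\phi_1+\phi_2)\big).
\end{equation}
For $\psi$ and $u$ the right side is $O(M^2(\log L)^3)=o(L^2)$, by Lemma \ref{lem_slow}. So \eqref{same} also holds with $U(x)=u(Lx)$ in place of $\Psi_\Gamma$. We have $\|\nab u\|\le CM$ and $\|1-|u|^2\|\le CM(\log L)^3$. Hence Theorem \ref{thm_gl} applies to $U$ with $\varepsilon=(\log L)^3/L$, for which $|\log\varepsilon|\sim\log L$. This gives $\mathbf m$. By Lemma \ref{lem_slow},
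\[
\frac4{\pi M^2}\int_\Lambda Aa\cdot a=\frac1{\pi|\log\varepsilon|}\int_\T A\nab U\cdot\nab\bar U+o(1).
\]

At any given point there are vectors $e,f$ with $e\otimes e+f\otimes f\le A$ and $2\,e\times f=Q$. Indeed, \eqref{AQ} says that $Q'=\operatorname{cof}(A^{-1/2})Q$ has length at most $2$. Write $Q'=2\,e'\times f'$ with $e'\perp f'$ and $|e'|,|f'|\le1$, and take $e=A^{1/2}e'$, $f=A^{1/2}f'$.

Now take a fine partition of unity $\sum\zeta_i^2=1$. Choose such vectors $e_i,f_i$ at one point of the support of each $\zeta_i$, and apply the product estimate to $\zeta_ie_i$ and $\zeta_if_i$. Summing over $i$ and refining the partition gives \eqref{lower}. The last claim follows from \eqref{e_norm}, on taking for $A$ half the identity matrix and for $Q$ any field with $|Q|\le1$.
\end{proof}

\subsection{Well-prepared data}

\begin{prop}\label{prop_data}
If $\cC_0$ is null-homologous in $\T$, there are states satisfying \eqref{wp}.
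\end{prop}

\begin{proof}
Let $d=\dist(\cdot,\cC_0)$. Let $\vartheta$ be the polar angle in the normal planes, relative to a smooth positively oriented orthonormal frame, and let $\zeta$ be a cutoff to a tubular neighborhood. The smooth closed form $d\zeta\wedge d\vartheta$ is a multiple of a Poincar\'e dual of $\cC_0$, so it is exact. We can thus add a smooth form to $\zeta\,d\vartheta$ so that the sum is closed outside $\cC_0$. Adding a constant form makes its periods lie in $2\pi\mathbb{Z}$. We obtain a map $e^{i\Theta}$ on $\T\setminus\cC_0$ with
\[
\curl\nab\Theta=2\pi\mathbf c_0,\qquad|\nab\Theta|=d^{-1}+O(1),\qquad|\nab^2\Theta|\le Cd^{-2}.
\]

Let $\eta$ be smooth, with $\eta=0$ near $0$ and $\eta=1$ on $[1,\infty)$. Define $\psi_*$ and $a_*$ on $\Lambda$ by $\psi_*(Lx)=\eta(Ld(x))e^{i\Theta(x)}$ and $a_*=\hal\im(\bar\psi_*\nab\psi_*)$. Then $\|a_*\|^2=\frac\pi2|\cC|M^2+O(L)$. The quantities $\|\nab\psi_*-2ia_*\psi_*\|$, $\|\nab^2\psi_*\|$, $\|1-|\psi_*|^2\|$ and $\cR(a_*)$ are all $O(L^{1/2})$.

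Let $\Pi=\Op\Gamma_0$, formed with $\psi_*$ and $a_*$. By Lemma \ref{lem_product}, $\Pi-\Pi^2=O_+(L^{1/2})$. By \eqref{basic} and \eqref{Cbound}, $\Pi_{11}-\Pi_{11}^*$ and $\Pi_{12}-\Pi_{12}^t$ are also $O_+(L^{1/2})$. Symmetrizing these two blocks gives a self-adjoint $\tilde\Gamma$ of the block form in \eqref{bdg}, with
\[
\|\tilde\Gamma-\Pi\|_++\|\tilde\Gamma-\tilde\Gamma^2\|_+\le CL^{1/2}.
\]

Let $\Gamma=F(\tilde\Gamma)$, where $F(x)$ equals $0$, $\hal$, $1$ for $x<\hal$, $x=\hal$, $x>\hal$ respectively. The relation $F(1-x)=1-F(x)$ ensures that the block form is preserved. Moreover
\[
|F(x)-x|\le2|x-x^2|,\qquad F(x)-F(x)^2\le4(x-x^2)^2 .
\]
So $\Gamma-\tilde\Gamma$ is self-adjoint, and it is the product of $\tilde\Gamma-\tilde\Gamma^2$ with a bounded operator. It therefore has a smooth kernel, and $\Gamma$ is a state. We also get $\Gamma-\Pi=O_+(L^{1/2})$ and $\Tr E\Sigma\le CL$. By \eqref{squares}, \eqref{Kf} and \eqref{stiff1},
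\[
\cE(\Gamma)=\rho\|a_*\|^2+O(L^{1/2}M),
\]
which is the required energy bound. The order parameter of $\Gamma$ satisfies $\|\psi-\psi_*\|\le CM$. By \eqref{same} and \eqref{jacdiff}, $\rho^{-1}\curl\mathbf j_\Gamma$ has the same limit as $\hal\curl(\eta(Ld)^2\nab\Theta)$, which is $\pi\mathbf c_0$.
\end{proof}

\section{Dynamics}\label{sec6}

We first construct the test field. For orthonormal pairs $e,f$, the inequality \eqref{calib} below is the type of estimate proved in \cite{jsmets} for a field of the form $F(d^2)\tau$. We need it for all pairs, and this is the reason for the term $(k\cdot y)^2$ in \eqref{X}.

\begin{lem}\label{lem_calib}
There is a smooth field $X$ on $[0,T_*]\times\T$, with $X=\tau$ on $\cC_t$ and $|X|<1$ elsewhere, such that the symmetric gradient $S$ of $\curl X$ satisfies
\begin{equation}\label{calib}
\big|\partial_tX\cdot(e\times f)+Se\cdot e+Sf\cdot f\big|\le C\Big(\frac{|e|^2+|f|^2}2-X\cdot(e\times f)\Big)
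\end{equation}
at every point and for all $e,f\in\R^3$.
\end{lem}

\begin{proof}
In a thin tube around $\cC_t$ write $x=c(t,s)+y$ with $y\perp\tau$, and let $d=|y|$. We regard $\tau$, the curvature vector $k=\partial_s\tau$ and the velocity $v=\tau\times k$ as functions of $(t,x)$, constant on each normal disc. Fix $k_0\ge1+\max|k|^2$ and set, near $\cC_t$,
\begin{equation}\label{X}
X=(1+g)\,\tau,\qquad g=\hal(k\cdot y)^2-k_0|y|^2 .
\end{equation}
In a thin enough tube, $0\le1+g\le1-d^2$. We extend $X$ to $\T$ by multiplying it with a cutoff function of $d$. Outside any smaller tube $|X|$ stays away from $1$, so \eqref{calib} holds there. It remains to consider small $d$.

The component of $\nab g$ normal to $\tau$ is $z=(k\cdot y)k-2k_0y$. Since $\nab s=\tau/(1-k\cdot y)$,
\[
Y=\curl X=\frac{1+g}{1-k\cdot y}\,v+z\times\tau .
\]
In particular $Y\cdot\tau=0$. Differentiating this relation in the direction $\tau$ gives
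\[
S\tau\cdot\tau=-\frac{Y\cdot k}{1-k\cdot y}=-z\cdot v+O(d^2).
\]
By \eqref{bf}, $\partial_ty=-v-\tau\,\partial_ts$. Hence $\partial_tX\cdot\tau=\partial_tg=-z\cdot v+O(d^2)$, and therefore
\begin{equation}\label{cal1}
\partial_tX\cdot\tau-S\tau\cdot\tau=O(d^2).
\end{equation}

On the curve we have $\partial_ts=0$ and $Y=v$. So $\partial_tX=\partial_sv=(\tau\cdot\nab)Y$ there, and this vector is normal to $\tau$. For $\mathbf n\perp\tau$ we have $\tau\cdot(\mathbf n\cdot\nab)Y=0$ and, on the curve,
\[
S\mathbf n\cdot\mathbf n=(k\cdot\mathbf n)(v\cdot\mathbf n)+(k\cdot\mathbf n)\,(k\times\tau)\cdot\mathbf n=0 .
\]
Consequently
\begin{equation}\label{cal2}
2S\mathbf n=(\partial_tX\cdot\mathbf n)\,\tau\qquad\text{on }\cC_t,\text{ for all }\mathbf n\perp\tau .
\end{equation}

Let $\mathcal H$ be the quadratic form on $\R^6$ inside the absolute value in \eqref{calib}. Decompose $(e,f)=\mathbf v+\mathbf v'$, where $\mathbf v$ lies in the plane $\{(\mathbf n,\tau\times\mathbf n):\mathbf n\perp\tau\}$ and $\mathbf v'$ is orthogonal to that plane. As $S$ is traceless, \eqref{cal1} gives $|\mathcal H(\mathbf v)|\le Cd^2|\mathbf v|^2$. The gradient of $\mathcal H$ at $(e,f)$ is
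\[
(f\times\partial_tX+2Se,\ \partial_tX\times e+2Sf).
\]
By \eqref{cal2} it vanishes on this plane when $d=0$. So at $\mathbf v$ it is $O(d|\mathbf v|)$, and
\[
|\mathcal H(e,f)|\le C\big(d^2|\mathbf v|^2+|\mathbf v'|^2\big).
\]
On the other hand $\tau\cdot(e\times f)\le\hal|\mathbf v|^2$. The bracket on the right of \eqref{calib} is therefore at least $\hal(d^2|\mathbf v|^2+|\mathbf v'|^2)$.
\end{proof}

Now let $\Gamma_L$ be well-prepared solutions. Since the energy is conserved, \eqref{C0} holds at all times with one constant $C_0$. With the field $X$ of Lemma \ref{lem_calib}, define the excess energy
\[
\cM_L(t)=\mathsf e(\Gamma_L(t))-\cP_{X(t)}(\Gamma_L(t)).
\]

\begin{prop}\label{prop_gronwall}
We have $\ \limsup_{L\to\infty}\ \sup_{t\in[0,T_*]}\cM_L(t)\le0$.
\end{prop}

\begin{proof}
Let $\lambda>0$. By \eqref{e_norm}, \eqref{P_norm} and conservation of energy, uniformly in $t$,
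\[
\lambda\cM_L-\frac{d\cM_L}{dt}\ge\frac4{\pi M^2}\int_\Lambda\Big(\frac\lambda2+S\Big)a\cdot a-\cP_{\lambda X-\partial_tX}+(c\lambda-C)\frac{D^2}{M^2}-o(1).
\]
Fix $\lambda$ so large that $c\lambda\ge C$, that $A=\frac\lambda2+S$ is positive definite, and that $\lambda$ exceeds the constant in \eqref{calib}. Then $A$ and $Q=\lambda X-\partial_tX$ satisfy \eqref{AQ} at every time.

Take any sequence $L\to\infty$ and any convergent sequence of times $t_L$. Proposition \ref{prop_compact}, applied to the states $\Gamma_L(t_L)$, shows that the right side above has a nonnegative lower limit along a subsequence. It follows that
\[
\frac{d\cM_L}{dt}\le\lambda\cM_L+o(1)\qquad\text{uniformly on }[0,T_*].
\]
By \eqref{wp} and \eqref{same}, $\cM_L(0)\le|\cC|-\int X(0)\cdot d\mathbf c_0+o(1)=o(1)$. Gronwall's lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L\to\infty$ along a sequence, and let $t_L\to t$. Pass to a subsequence along which Proposition \ref{prop_compact} applies to $\Gamma_L(t_L)$, and along which $\mathsf e$ and $D/M$ converge. By that proposition and Proposition \ref{prop_gronwall},
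\[
|\mathbf m|(\T)+c\lim\frac{D^2}{M^2}\le\lim\mathsf e\le\int X(t)\cdot d\mathbf m\le|\mathbf m|(\T).
\]
Hence $D=o(M)$. Moreover $\mathbf m$ is carried by $\{|X(t)|=1\}=\cC_t$ and is directed along $\tau$. Since $\mathbf m$ has no boundary, its multiplicity on each component $\cC_t^i$ is a constant integer $m_i$.

To see that $m_i=1$, choose smooth functions $\zeta_i(t,x)$ equal to $1$ on $\cC_t^i$ and to $0$ on the other components. The function
\[
t\mapsto|\cC^i|^{-1}\,\cP_{\zeta_i(t)X(t)}(\Gamma_L(t))
\]
is continuous. By what we have just shown, its distance to the integers tends to zero uniformly in $t$. At $t=0$ it tends to $1$, by \eqref{wp}. So it tends to $1$ uniformly in $t$, and $\mathbf m=\mathbf c_t$. As the sequences were arbitrary, \eqref{law} follows from \eqref{same}, and $D=o(M)$ uniformly in $t$.

Finally, $j-a=\hal\im\big(\bar\psi(\nab\psi-2ia\psi)\big)+(|\psi|^2-1)a$. Lemma \ref{lem_bounds} thus gives $\|j-a\|+\|\Gamma-\Op\Gamma_0\|_2\le CD$. Together with \eqref{basic}, this proves \eqref{local_eq}.
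\end{proof}

\end{document}
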